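\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{(\Alph{assumption})}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ex}{\mathbf E}
\DeclareMathOperator{\Prob}{\mathbf P}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ff}{\mathfrak f}
\newcommand{\avg}[1]{\langle #1\rangle}
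\newcommand{\mx}[1]{\|#1\|_{\max}}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{hs}}}
\newcommand{\wt}{\widetilde}

\title[Random signings of regular graphs]{Random Signings of Regular Graphs:\\ Edge Universality and Ramanujan Towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the extreme eigenvalues of a randomly signed $d$-regular graph have Tracy-Widom fluctuations around $\pm2\sqrt{d-1}$, independently at the two edges. The degree $d\ge3$ is fixed and the graph is deterministic; it only has to be an expander with few, well separated short cycles. About $69\%$ of the $2$-lifts of such a graph therefore have no new eigenvalue outside the Ramanujan interval. This confirms the Bilu-Linial conjecture for almost all regular graphs and yields, for every $d\ge3$, an infinite tower of $2$-lifts consisting of non-bipartite Ramanujan graphs.
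\end{abstract}
\maketitle

\section{Introduction}

The Tracy-Widom law \cite{TW} describes the extreme eigenvalues of a great variety of random matrices, and a basic question is how little randomness suffices to produce it. After Wigner matrices \cite{Sos} and generalized Wigner matrices \cite{BEY}, Alt, Erd\H os, Kr\"uger and Schr\"oder \cite{AEKS} obtained it at all regular edges of matrices with general expectation and decaying correlations; see also \cite{EHR}. Their theory is a mean field theory. Its \emph{flatness} assumption requires each of the $n^2$ matrix entries to have variance of order $1/n$.

Beyond mean field, the known results are of two kinds. When the positions of the non-zero entries are prescribed, as for band matrices \cite{So2} and more general variance profiles \cite{LZ}, the number of entries per row has to grow like a power of $n$. Sparser matrices have been treated when these positions are themselves random. This is the case for Erd\H os-R\'enyi graphs \cite{LS}, for Sodin's theorem on random regular graphs with random signs \cite{So1}, and for the theorem of Huang, McKenzie and Yau \cite{HMY} on random regular graphs of fixed degree. The recent results on bulk statistics \cite{HHW} and on random lifts \cite{HX} also concern random graphs. Averaging over the graph restores a mean field structure, which is used through subgraph probabilities or by rewiring edges.

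In this paper the graph is deterministic and has fixed degree $d\ge3$. The only randomness is one independent sign per edge. We prove edge universality for the signed adjacency matrix under three checkable conditions: the graph is an expander, its short cycles are far apart, and it does not have too many cycles of any given length. The conditions hold for almost all regular graphs and for almost all non-bipartite graphs of Lubotzky, Phillips and Sarnak \cite{LPS}. To our knowledge this is the first Tracy-Widom theorem on a prescribed graph of bounded degree.

The model is central in the theory of expanders. A signing encodes a $2$-lift of the graph, and the signed adjacency matrix carries the new eigenvalues of the lift. Bilu and Linial \cite{BL} conjectured that some signing always has spectral radius at most $2\sqrt{d-1}$. Their aim was to build Ramanujan graphs of every degree by lifting repeatedly. Marcus, Spielman and Srivastava \cite{MSS} proved the one-sided bound and thereby completed this programme for bipartite graphs. For both sides at once, Mohanty, O'Donnell and Paredes \cite{MOP} proved the bound $2\sqrt{d-1}+o(1)$ for graphs whose short cycles are far apart. Non-bipartite Ramanujan graphs of every degree exist by \cite{HMY}, but that theorem says nothing about their lifts.

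We show that under our conditions the exact two-sided bound holds with probability tending to $0.69\ldots$. We also show that a Ramanujan lift can be chosen to satisfy the conditions again, which gives infinite non-bipartite Ramanujan towers in every degree. Here a theorem on individual graphs is indispensable, since already the second floor of a tower has a non-trivial automorphism and is thus atypical among regular graphs.

As in \cite{AEKS}, the main work is a local law at the edge, obtained from an approximate quadratic equation for the one unstable direction. Dyson Brownian motion is not available, since it would destroy the support of the matrix. Instead we verify the microscopic loop equations, which were used for regular graphs in \cite{HMY} and which characterise the Airy process by a theorem of Bourgade and Huang \cite{BH}. Two observations make this possible. First, for the resolvent of the non-backtracking matrix, the flip of one sign is described by an exact quadratic identity. It yields an equation all of whose terms have size $n^{-2/3}$, so that they need only be evaluated to leading order. Second, after the paths of logarithmic length have been subtracted, this resolvent responds to sign flips by an approximate gauge transformation, with a small \emph{relative} error. Its quadratic statistics then follow the non-backtracking random walk, whose mixing replaces flatness.

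Several tools are borrowed. Resampling on the boundary of a ball was introduced, with edge switchings, in \cite{BHY}. Our path counting is in the style of \cite{Bor,MOP}, the recursive moment estimate follows \cite{LS}, and tail bounds were derived from loop equations in \cite{BMP}.

The main results are stated in Section~\ref{sec:main}. Section~\ref{sec:law} proves the local law, using the analysis of the non-backtracking resolvent carried out in Section~\ref{sec:nb}. Universality is proven in Section~\ref{sec:univ} and the towers are constructed in Section~\ref{sec:tower}. The appendix contains the path counting.

\subsection*{Notations}
We write $f\lesssim g$ if $f\le Cg$, and $f\sim g$ if also $g\lesssim f$. Constants do not depend on the size $N$ of the graph. A statement ``for $\ell\lesssim\log N$'' is meant for $\ell\le C\log N$ with any fixed $C$. For a matrix $M$ we denote by $\avg M$ the normalised trace, by $\|M\|$ the operator norm, and we set $\mx M:=\max|M_{xy}|$ and $\hs M^2:=\sum|M_{xy}|^2$. We also write $M(x,y)$ for $M_{xy}$.

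An event holds \emph{with very high probability} if, for every $D$, it fails with probability at most $N^{-D}$ for large $N$. We write $U\prec V$ or $U=O_\prec(V)$ if $|U|\le N^\epsilon V$ with very high probability for every $\epsilon>0$, uniformly in all parameters. The phrase ``on an event'' means that $U$ is multiplied by its indicator function. Our random variables and their derivatives in the spectral parameter are bounded by powers of $N$. Hence such estimates can be used inside expectations and, by a net argument, hold simultaneously for all spectral parameters considered.

\section{Main results}\label{sec:main}

Fix $d\ge3$ and put $q:=d-1$. Let $X$ be a simple $d$-regular graph on $n$ vertices. We call its undirected edges \emph{bonds} and reserve the word \emph{edge} for its $N:=dn$ directed edges. The reverse of $e$ is $\bar e$. We write $e\to f$, and call $f$ a \emph{child} of $e$, if $f\ne\bar e$ starts where $e$ ends. A \emph{path} is a sequence of edges $e_0\to\dots\to e_j$, and we say that it leads from $e_0$ to $e_j$ in $j$ steps. Thus all paths are non-backtracking. The non-backtracking random walk has the doubly stochastic transition matrix $P_{ef}:=q^{-1}\mathbf 1(e\to f)$.

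Let $\sigma_b$ be independent uniform signs indexed by the bonds, and consider the $n\times n$ matrix
\[
H_{vv'}:=q^{-1/2}\sigma_{\{v,v'\}}\mathbf 1(\{v,v'\}\text{ is a bond}),
\]
with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. We assume the following for some fixed $\gamma\in(0,1/10)$. All estimates and limits are uniform over the graphs satisfying these assumptions with given $d$ and $\gamma$.

\begin{assumption}[Expansion]\label{ass:A}
Apart from the simple eigenvalue $d$, the spectrum of the adjacency matrix of $X$ lies in $[-d+\gamma,d-\gamma]$.
\end{assumption}
\begin{assumption}[Separated short cycles]\label{ass:B}
Every ball of radius $R:=\lfloor\gamma\log N\rfloor$ in $X$ contains at most one cycle.
\end{assumption}
\begin{assumption}[Few cycles]\label{ass:C}
We have $T(X):=\sup_{\ell\ge1}\Tr P^\ell\le N^{1/3-\gamma}$.
\end{assumption}

Note that $q^\ell\Tr P^\ell$ is the number of closed paths with $\ell$ steps.

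\begin{proposition}[Examples]\label{prop:ex}
For some $\gamma=\gamma(d)$, Assumptions \ref{ass:A}--\ref{ass:C} are satisfied by
\begin{enumerate}[(i)]
\item all but a fraction $o(1)$ of the $d$-regular graphs on $n$ labelled vertices;
\item the non-bipartite Lubotzky-Phillips-Sarnak graphs $X^{q,p}$ on $\mathrm{PSL}_2(\mathbb F_p)$, for a fixed prime $q\equiv1\bmod4$ and all but $O(y^{1/2}\log^2y)$ of the admissible primes $p\le y$.
\end{enumerate}
\end{proposition}

For $\lambda\in\C\setminus\R$ define $z=z(\lambda)$ by $\lambda=z+1/z$ and $|z|<1$, and set
\[
G:=(\lambda-H)^{-1},\qquad m_d:=\frac{z}{1-z^2/q},\qquad \Delta:=\avg G-m_d .
\]
The function $m_d$ is the Cauchy transform of the Kesten-McKay law, scaled to $[-2,2]$. Since $H$ and $-H$ have the same distribution, we state the local law at the right edge, in the domain
\[
\DD:=\{2+x+\ii\eta\;:\;0\le x\le d,\ N^{-2/3}\le\eta\le1\}.
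\]

\begin{theorem}[Edge local law]\label{thm:law}
Under Assumptions \ref{ass:A}--\ref{ass:C} we have, uniformly in $\DD$,
\[
|\Delta|\prec N^{-1/3},\qquad \max_v|\Im G_{vv}|\prec\sqrt\eta .
\]
Moreover, for every $\epsilon>0$ there is $c>0$ such that
\begin{equation}\label{outside}
|\Delta|\prec N^{-1/3-c}\qquad\text{if }x\ge N^{-2/3+\epsilon}.
\end{equation}
\end{theorem}

\begin{corollary}[No outliers and delocalisation]\label{cor:out}
Under the same assumptions, for every $\epsilon>0$ the following holds with very high probability. We have $\|H\|\le2+N^{-2/3+\epsilon}$, and each normalised eigenvector with $|\lambda_i|\ge2-N^{-2/3+\epsilon}$ has entries bounded by $N^{-1/2+\epsilon}$.
\end{corollary}

Our main result identifies the fluctuations. Let $\mathfrak a_1>\mathfrak a_2>\dots$ be the Airy$_1$ point process, i.e.\ the edge scaling limit of the GOE, and let $F_1$ be the Tracy-Widom distribution function of $\mathfrak a_1$. Its value at zero is $F_1(0)=0.8319\ldots$, see e.g.\ \cite{Born}.

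\begin{theorem}[Edge universality]\label{thm:univ}
Let Assumptions \ref{ass:A}--\ref{ass:C} hold and set $\cA:=d(d-1)/(d-2)^2$. For each fixed $k$, as $n\to\infty$, the two vectors
\[
(\cA n)^{2/3}(\lambda_1-2,\dots,\lambda_k-2),\qquad (\cA n)^{2/3}(-\lambda_n-2,\dots,-\lambda_{n-k+1}-2)
\]
converge jointly in distribution to two independent copies of $(\mathfrak a_1,\dots,\mathfrak a_k)$. In particular,
\begin{equation}\label{69}
\Prob(\|H\|\le2)\longrightarrow F_1(0)^2=0.69\ldots
\end{equation}
\end{theorem}

\begin{corollary}[Bilu-Linial signings]
Every sufficiently large graph satisfying \ref{ass:A}--\ref{ass:C} has a signing of spectral radius at most $2\sqrt{d-1}$. In particular, this holds for almost all $d$-regular graphs.
\end{corollary}

We call a $d$-regular graph \emph{Ramanujan} if all its eigenvalues except one lie in $[-2\sqrt q,2\sqrt q]$. Such a graph is connected and not bipartite. The $2$-lift $X^\sigma$ has vertices $(v,\pm)$, and it joins $(v,i)$ to $(v',\sigma_{\{v,v'\}}i)$ for each bond $\{v,v'\}$. Its spectrum is the union of the spectra of $X$ and $\sqrt qH$.

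\begin{theorem}[Ramanujan towers]\label{thm:tower}
For every $d\ge3$ there is an infinite sequence $X_0,X_1,\dots$ of non-bipartite $d$-regular Ramanujan graphs in which each graph is a $2$-lift of the previous one. All but a fraction $o(1)$ of the Ramanujan graphs on $n$ labelled vertices can serve as $X_0$.
\end{theorem}

\begin{remark}
The short cycles enter the quadratic equation \eqref{quad1} below through a term of size about $T(X)/N$, which competes with the Tracy-Widom scale $N^{-2/3}$. We therefore expect the exponent $1/3$ in \ref{ass:C} to be optimal, but we do not prove this. We make no claim about the Bilu-Linial conjecture for arbitrary graphs.
\end{remark}

\section{Proof of the local law}\label{sec:law}

The proof consists of an exact identity for $\Delta$, a probabilistic evaluation of its terms, a stability analysis and a bootstrap. Throughout we set $\nu:=N^{-1/3-\gamma/2}$, so that $T(X)\le N\nu^2$.

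\subsection{An exact identity}
Let $\sigma_e$ be the sign of the bond of $e$ and define
\[
B_{ef}:=q^{-1/2}\sigma_e\mathbf 1(e\to f),\quad \Omega_{ef}:=\sigma_e\mathbf 1(f=\bar e),\quad S_{ev}:=\mathbf 1(e\text{ starts at }v),\quad Y_\ell:=B^\ell\Omega .
\]
Then $Y_\ell(e,f)$ is $q^{-\ell/2}$ times the sum of $\sigma_{e_0}\cdots\sigma_{e_\ell}$ over all paths from $e$ to $\bar f$ in $\ell$ steps. In particular $Y_\ell$ is symmetric. We have $\Omega^2=1$, $\Omega B=q^{-1/2}(SS^t-1)$, $S^tS=d$ and $S^t\Omega S=\sqrt qH$. With $u:=z/\sqrt q$, the Woodbury formula gives
\begin{equation}\label{wood}
(1-zB)^{-1}\Omega=(\Omega+u-uSS^t)^{-1}=\frac{\Omega-u+q^{-1/2}(\Omega-u)SGS^t(\Omega-u)}{1-u^2}.
\end{equation}
The corresponding identity for determinants is the Ihara-Bass formula \cite{Bass},
\begin{equation}\label{ihara}
\det(1-zB)=(1-u^2)^{N/2-n}z^n\det(\lambda-H).
\end{equation}
For a second parameter $\wt z$, with $\wt u:=\wt z/\sqrt q$, we have
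\begin{equation}\label{SS}
S^t(\Omega-u)(\Omega-\wt u)S=d(1+u\wt u)-(z+\wt z)H .
\end{equation}
Using also $S^t(\Omega-u)^2\Omega S=\sqrt q(1+u^2)H-2ud$ and $HG=\lambda G-1$, we obtain from \eqref{wood}
\begin{equation}\label{traces}
\avg{(1-zB)^{-1}\Omega}=\beta\Delta,\qquad \avg{(1-zB)^{-1}-1}=\frac{1-z^2}{dz}\Delta,\qquad \beta:=\frac{q-1}{d\sqrt q}=(d\cA)^{-1/2}.
\end{equation}

For a bond $b=\{e,\bar e\}$ let $\Pi_b$ be the projection onto its two edges, and consider the $2\times2$ matrix
\[
Z_b:=\Pi_b\big((1-zB)^{-1}-1\big)\Pi_b .
\]
A superscript $b$ indicates that a quantity is evaluated after flipping $\sigma_b$.

\begin{lemma}[Summation by parts]\label{lem:sbp}
We have
\begin{equation}\label{flip1}
Z_b+Z_b^b=-2Z_b^bZ_b,\qquad \frac{\det(\lambda-H^b)}{\det(\lambda-H)}=\det(1+2Z_b).
\end{equation}
Consequently, for any function $\Phi$ of the signs,
\begin{equation}\label{sbp}
\Ex\Big[\Phi\,\frac1N\sum_b\Tr\big(Z_b+Z_b^bZ_b\big)\Big]=\frac1{2N}\sum_b\Ex\big[(\Phi-\Phi^b)\Tr Z_b\big].
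\end{equation}
\end{lemma}
\begin{proof}
Since $B^b=B-2\Pi_bB$, the resolvent identity restricted to $b$ reads $Z_b^b=Z_b-2(1+Z_b^b)Z_b$. For the same reason $\det(1-zB^b)/\det(1-zB)=\det(1+2Z_b)$, and we apply \eqref{ihara}. Finally, the flip preserves the distribution of the signs, so $\Ex[\Phi^b\Tr Z_b]=\Ex[\Phi\Tr Z_b^b]=-\Ex[\Phi\Tr(Z_b+2Z_b^bZ_b)]$.
\end{proof}

\subsection{Probabilistic bounds}
We treat short and long paths separately. The following lemma is proven in the appendix.

\begin{lemma}[Short paths]\label{lem:short}
For $1\le\ell\lesssim\log N$ we have
\begin{equation}\label{short}
\|Y_\ell\|\prec1,\qquad \sum_e\big(Y_\ell(e,e)^2+Y_\ell(e,\bar e)^2\big)+|\Tr B^\ell|\prec 1+T(X).
\end{equation}
Moreover, $\mx{Y_\ell}\le2q^{-\ell/2}$ for $\ell\le R$, and $\mx{Y_\ell}\prec N^{-\gamma/40}$ for $R\le\ell\lesssim\log N$.
\end{lemma}

The long paths make up the symmetric matrix $E=E(z)$ defined by
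\begin{equation}\label{defE}
E:=(zB)^L(1-zB)^{-1}\Omega=(1-zB)^{-1}\Omega-\sum_{0\le\ell<L}z^\ell Y_\ell,\qquad \Lambda(z):=\nu+\mx E .
\end{equation}
The next proposition is the core of the argument. It is proven in Section~\ref{sec:nb}.

\begin{proposition}[Long paths]\label{prop:long}
There are integers $J\lesssim\log N$ and $3\log N\le L\lesssim\log N$ such that for every $\delta>0$ there is $c>0$ with the following property. Let $z,\wt z$ be non-real points of the unit disc and $\wt E:=E(\wt z)$. On the event that $\Lambda:=\max\{\Lambda(z),\Lambda(\wt z)\}\le N^{-\delta}$ we have
\begin{align}
|1-z^2||\avg E|&\prec\nu+N^{-c}\Lambda,\label{long1}\\
\mx E&\prec|\avg E|+N^{-1}\hs E+\nu+N^{-c}\Lambda,\label{long2}\\
N^{-1}\textstyle\sum_eE_{ee}E_{\bar e\bar e}&=\avg E^2+O_\prec(N^{-c}\Lambda^2),\label{long3}\\
N^{-1}\textstyle\sum_eE_{e\bar e}\wt E_{e\bar e}&=(z\wt z)^{2J}N^{-2}\Tr E\wt E+O_\prec(\nu\Lambda+N^{-c}\Lambda^2).\label{long4}
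\end{align}
\end{proposition}

We record how $E$ and $G$ control each other. Multiplying \eqref{wood} by $\Omega+u$ from both sides expresses each entry of $G$ through four entries of $(1-zB)^{-1}\Omega$. The polynomial in \eqref{defE} has real coefficients, and it and its derivative have norm $O_\prec(1)$ in the unit disc. Therefore
\begin{equation}\label{EG}
\begin{gathered}
|\Im G_{vv}|\prec|\Im z|+\Lambda(z),\qquad \hs E^2\prec N+\hs G^2,\qquad \avg E=\beta\Delta+O_\prec(\nu),\\
\Lambda(\wt z)\prec\Lambda(z)+|\wt z-z|+\mx{\wt G-G}.
\end{gathered}
\end{equation}
For the third relation we used \eqref{traces} and $\avg{Y_\ell}\prec\nu$, which follows from \eqref{short}. We also have
\begin{equation}\label{Zb}
\bigg\|Z_b-\sigma_b\begin{pmatrix}E_{e\bar e}&E_{ee}\\E_{\bar e\bar e}&E_{e\bar e}\end{pmatrix}\bigg\|\le p_b:=\sum_{1\le\ell<L}\|\Pi_bY_\ell\Pi_b\|,\qquad p_b\prec1,\qquad \frac1N\sum_bp_b^2\prec\nu^2 .
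\end{equation}

\begin{lemma}[Quadratic terms]\label{lem:quad}
Suppose that $\Lambda(z)+\Lambda(\wt z)\prec\theta$ for a deterministic $\theta\in[\nu,N^{-\delta}]$, and set
\[
\cP:=\frac{1-z^2}{dz}\Delta-\beta^2\Delta^2 .
\]
Then, with some $c=c(\delta)>0$,
\begin{align}
N^{-1}\textstyle\sum_b\Tr(Z_b+Z_b^bZ_b)&=\cP-z^{4J}N^{-2}\Tr E^2+O_\prec(\nu\theta+N^{-c}\theta^2),\label{quad1}\\
N^{-1}\textstyle\sum_b\Tr Z_b(z)\Tr Z_b(\wt z)&=2(z\wt z)^{2J}N^{-2}\Tr E\wt E+O_\prec(\nu\theta+N^{-c}\theta^2).\label{quad2}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{Zb} we have $\|Z_b\|\prec1$, hence also $\|Z_b^b\|\prec1$. Thus \eqref{flip1} gives $\|Z_b^b\|\prec\|Z_b\|$ and $\Tr Z_b^bZ_b=-\Tr Z_b^2+O_\prec(\|Z_b\|^3)$. The average of $\|Z_b\|^3$ is $O_\prec(\nu^2+\theta^3)$. In the quadratic terms we replace $Z_b$ by the matrix in \eqref{Zb}, at a cost $O_\prec(\nu\theta)$ by Cauchy-Schwarz. This matrix has trace $2\sigma_bE_{e\bar e}$, and its square has trace $2E_{e\bar e}^2+2E_{ee}E_{\bar e\bar e}$. Now apply \eqref{long3}, \eqref{long4} and \eqref{EG}. The linear term $N^{-1}\sum_b\Tr Z_b$ is given exactly by \eqref{traces}.
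\end{proof}

\subsection{Stability}
Let $\DD(\eta_1)$ be the part of $\DD$ where $\eta\ge\eta_1$. In $\DD$ we have $|z|\sim1$, $|1-z^2|\sim a:=\sqrt{x+\eta}$ and $|\Im z|\lesssim\eta/a\le\sqrt\eta$.

\begin{proposition}\label{prop:stab}
If $\Lambda\prec N^{-\delta}$ in $\DD(\eta_1)$ for some $\delta>0$, then $\Lambda\prec N^{-1/3}$ and \eqref{outside} hold in $\DD(\eta_1)$.
\end{proposition}
\begin{proof}
Suppose that $\Lambda\prec\theta$ in $\DD(\eta_1)$, where $\theta\in[N^{-1/3},N^{-\delta}]$ does not depend on $\lambda$. Then $\Delta\prec\theta$. By the Ward identity and \eqref{EG},
\[
\frac1N\sum_{v'}|G_{vv'}|^2=\frac{|\Im G_{vv}|}{N\eta}\prec\frac{\sqrt\eta+\theta}{N\eta}\lesssim\theta N^{-1/3}.
\]
The same holds for $G^b$. Since $\Delta^b-\Delta=\avg{G^b(H^b-H)G}$, we conclude that
\begin{equation}\label{ward}
N^{-2}\hs E^2+|\Delta^b-\Delta|\prec\theta N^{-1/3},\qquad |\cP^b-\cP|\prec\varpi:=(a+\theta)\theta N^{-1/3}.
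\end{equation}
We apply \eqref{sbp} with $\Phi=\cP^{p-1}\overline{\cP}{}^p$. By \eqref{quad1}, \eqref{ward} and $N^{-1}\sum_b|\Tr Z_b|\prec\theta$, we find for all $\epsilon,D>0$
\[
\Ex|\cP|^{2p}\lesssim N^\epsilon\big(\theta N^{-1/3}+N^{-c}\theta^2\big)\Ex|\cP|^{2p-1}+N^\epsilon\theta\varpi\Ex(|\cP|+\varpi)^{2p-2}+N^{-D}.
\]
As $p$ is arbitrary, the inequalities of Young and Markov yield
\begin{equation}\label{Pbound}
\cP\prec\chi\,\theta(a+\theta),\qquad \chi:=\big(N^{1/3}(\sqrt x+\theta)\big)^{-1/2}+N^{-c}.
\end{equation}

Fix $x$ and put $\vartheta:=N^\epsilon\sqrt\chi\,\theta$. With very high probability, $|\cP|\le N^{-\epsilon/2}\vartheta(a+\vartheta)$ for all $\eta\in[\eta_1,1]$. At $\eta=1$ we have $|\Delta|=o(a)$. As long as $a\ge\vartheta$ we have $|\cP|=o(a^2)$. By continuity in $\eta$, the quantity $\Delta$ then stays close to the root $0$ of $\cP$, so that $|\Delta|\lesssim|\cP|/a\lesssim\vartheta$. If $a<\vartheta$, then $|\Delta|\lesssim a+|\cP|^{1/2}\lesssim\vartheta$ directly. Hence $\Delta\prec\sqrt\chi\,\theta$, and \eqref{long2} and \eqref{ward} give
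\[
\Lambda\prec\sqrt\chi\,\theta+(\theta N^{-1/3})^{1/2}+N^{-c}\theta .
\]
This improves $\theta$ by a fixed power of $N$ as long as $\theta\ge N^{-1/3+\epsilon}$. Iteration proves $\Lambda\prec N^{-1/3}$. Finally, the bound $\Delta\prec\sqrt\chi\,\theta$ with $\theta=N^{-1/3}$ gives \eqref{outside}.
\end{proof}

\subsection{Bootstrapping}
\begin{proof}[Proof of Theorem~\ref{thm:law} and Corollary~\ref{cor:out}]
We will show that
\begin{equation}\label{Lambda}
\Lambda\prec N^{-1/3}\quad\text{in }\DD .
\end{equation}
At $\eta=1$ we have $|z|\le2/3$, so $\|E\|\prec|z|^L\le N^{-1}$. Let $c$ be the constant of Proposition~\ref{prop:long} for $\delta=1/10$, and let $\tau:=\min\{c,1/100\}$. For $\eta\ge N^{-\tau}$ we have $|1-z^2|\gtrsim N^{-\tau/2}$ and $\hs E\prec N^{1/2+\tau}$. On the event $\Lambda\le N^{-1/10}$, the bounds \eqref{long1} and \eqref{long2} therefore give
\[
\Lambda\prec N^{\tau/2}\nu+N^{\tau-1/2}+N^{-c/2}\Lambda,\qquad\text{hence}\qquad\Lambda\prec N^{-1/4}.
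\]
Because of this gap in the possible values of $\Lambda$, continuity in $\eta$ shows that $\Lambda\prec N^{-1/4}$ in $\DD(N^{-\tau})$. By Proposition~\ref{prop:stab}, \eqref{Lambda} holds there.

Next suppose that \eqref{Lambda} holds in $\DD(\eta_1)$ with $\eta_1\le N^{-\tau}$. Then $\Im G_{vv}\prec\sqrt{\eta_1}$ at height $\eta_1$, by \eqref{EG}. The function $\eta|\Im G_{vv}|$ increases with $\eta$, and $\mx{\partial_\eta G}\le\max_v|\Im G_{vv}|/\eta$. So when $\eta$ decreases from $\eta_1$ to $N^{-\tau/4}\eta_1$, the entries of $G$ change by $O_\prec(N^{\tau/4}\sqrt{\eta_1})$, while $z$ changes by $O(\sqrt{\eta_1})$. By \eqref{EG} we get $\Lambda\prec N^{-\tau/4}$ in $\DD(N^{-\tau/4}\eta_1)$, and Proposition~\ref{prop:stab} extends \eqref{Lambda} to this domain. Finitely many such steps prove \eqref{Lambda} and \eqref{outside}. The theorem follows from \eqref{EG}.

An eigenvalue at $2+x$ with $x\ge N^{-2/3+\epsilon}$ would force $|\Im\avg G|\ge N^{-1/3}$ at $\eta=N^{-2/3}$. This contradicts \eqref{outside}, because $|\Im m_d|\lesssim\eta/\sqrt x$. If $|\lambda_i-2|\le\eta:=N^{-2/3+\epsilon}$, then the squared $v$-th entry of the eigenvector is at most $2\eta|\Im G_{vv}(2+\ii\eta)|\prec\eta^{3/2}$. The left edge follows by symmetry.
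\end{proof}

\section{Analysis of the non-backtracking resolvent}\label{sec:nb}

In this section we prove Proposition~\ref{prop:long}. We use two facts about the random walk. First, there is an integer $J$ with $3\log N\le J\lesssim\log N$ and
\begin{equation}\label{mix}
|(P^j)_{ef}-N^{-1}|\le N^{-3}\qquad\text{for }j\ge J .
\end{equation}
Indeed, \eqref{wood} with all signs equal to $+1$ and Assumption \ref{ass:A} show that $(1-wP)^{-1}$ is bounded on a circle $|w|=1+c$. Its only singularity inside is the simple pole at $w=1$ coming from the constant vector, so Cauchy's formula gives \eqref{mix}. Second, in a graph with at most one cycle, two vertices are joined by at most two paths of a given length. Hence \ref{ass:B} implies
\begin{equation}\label{atoms}
(P^j)_{ef}\le2q^{-\min\{j,R\}}.
\end{equation}

We treat two kinds of families of symmetric matrices at once,
\[
F_\ell:=\zeta^\ell B^\ell(1-zB)^{-1}\Omega,\qquad\text{where either }\zeta=z\ \text{ or }\ (z,\zeta)=(0,1).
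\]
In the first case $F_\ell-F_{\ell+1}=z^\ell Y_\ell$, and in the second case $F_\ell=Y_\ell$. In both cases
\begin{equation}\label{rec}
F_{\ell+1}=\zeta BF_\ell=\zeta F_\ell B^t .
\end{equation}
All levels $\ell$ below are $O(\log N)$. We suppose that, for some deterministic $\nu_0\ge\nu$ and $R\le L_0\lesssim\log N$,
\begin{equation}\label{hyp}
\mx{Y_\ell}\prec\nu_0\qquad\text{for }\ell\ge L_0 .
\end{equation}
Put $L:=2L_0+2J+4R$. Given two families $F,\wt F$, set $\Lambda:=\nu_0+\max\{\mx{F_L},\mx{\wt F_L}\}$. Then
\begin{equation}\label{levels}
\mx{F_\ell-F_{\ell'}}\prec\nu_0,\qquad\mx{F_\ell}\prec\Lambda\qquad\text{for }\ell,\ell'\ge L_0 .
\end{equation}
We may assume $\delta\le\gamma/80$. All estimates in Lemmas~\ref{lem:gauge}--\ref{lem:entry} are meant on the event $\Lambda\le N^{-\delta}$, and the exponents $c>0$ depend only on $d,\gamma,\delta$. We use the length scales
\[
r_*:=\lfloor\delta\log_qN\rfloor\le R/50,\qquad \rho_0:=\lfloor10^{-8}r_*\rfloor .
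\]

\subsection{Approximate gauge covariance}
A set $I$ of edges is called \emph{$r$-free} if $I\cap\bar I=\emptyset$ and no path leads from $I$ to $I\cup\bar I$ in $j$ steps with $1\le j\le r$. Given $I$, let $\xi_x=\xi_{\bar x}$, $x\in I$, be uniform signs, independent of each other and of $\sigma$, and let $\xi_x:=1$ on all other edges. We also view $\xi$ as a diagonal matrix. A prime refers to the signing $\sigma':=\xi\sigma$. Note that $\sigma'$ is uniformly distributed and independent of $\xi$.

\begin{lemma}\label{lem:gauge}
Let $r\le r_*$ with $r\sim\log N$, and let $I$ be $r$-free with $|I|\lesssim q^{r/10}$. For $\ell\ge2L_0$ and $x,y\in I$,
\[
F_\ell(x,y)=\xi_x\xi_yF'_\ell(x,y)+O_\prec(q^{-r/4}\Lambda).
\]
\end{lemma}
\begin{proof}
From $B'=\xi B$ and $\Omega'=\xi\Omega$ we get $Y_k'-Y_k=\sum_{i+j=k}B^i(1-\xi)Y_j'$ by induction. We multiply by $\zeta^\ell z^{k-\ell}$ and sum over $k\ge\ell$, first for small $z$. With $h:=\lfloor\ell/2\rfloor$, we split the sum into the regions $i<h$, $j<\ell-h$, and the rest. The terms $i=0$ and $j=0$ contribute $(1-\xi)F_\ell'$ and $F_\ell(\xi-1)$, respectively. This gives the rational identity
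\begin{equation}\label{gauge}
\xi F'_\ell-F_\ell\xi=\sum_{i=1}^{h-1}\zeta^iB^i(1-\xi)F'_{\ell-i}+\sum_{j=1}^{\ell-h-1}\zeta^jF_{\ell-j}\Omega(1-\xi)Y'_j+F_h\Omega(1-\xi)F'_{\ell-h}.
\end{equation}
The matrix $1-\xi$ is supported on $I\cup\bar I$. Put $\omega:=q^{-r/2}$ and $K:=|I|$. By freeness, path reversal and Lemma~\ref{lem:short}, the entries of $B^i$ in the blocks $I\times(I\cup\bar I)$ and $\bar I\times\bar I$ are $O_\prec(\omega)$. So are the entries of $Y_j'$ in the block $(I\cup\bar I)\times I$. The entries of $B^i$ in the block $\bar I\times I$ are $O_\prec(1)$, and $\mx{F_h}\prec\Lambda\le\omega$.

Fix $y\in I$ and let $U,\bar U$ be the maxima of $|F'_\ell(x,y)|$ over $x\in I$ and over $x\in\bar I$. The first bound in \eqref{levels} also holds for $F'$. Hence the $(x,y)$ entry of the right side of \eqref{gauge} is $O_\prec(K\omega(\Lambda+U+\bar U))$ for $x\in I$, while the rows in $\bar I$ give $\bar U\prec K(\Lambda+U)+K\omega\bar U$. Since $K^2\omega\lesssim q^{-r/4}$ is a negative power of $N$, we conclude that $U\prec\Lambda$ and $\bar U\prec K\Lambda$. The claim follows.
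\end{proof}

\subsection{Equidistribution}
In this subsection $r:=\lfloor\rho_0/4\rfloor$. A tuple of edges is called \emph{odd} if its entries form an $r$-free set and some edge occurs in it an odd number of times.

\begin{lemma}[Odd monomials]\label{lem:odd}
Let $\ell\ge2L_0$, and let $M(\mathbf x)$ be $F_\ell(x_1,x_2)$ or $F_\ell(x_1,x_2)\wt F_\ell(x_3,x_4)$, of degree $k=1$ or $2$. Let $\mu$ be a deterministic measure of mass $O(1)$ on odd tuples, whose one-dimensional marginals have atoms of size $O(q^{-4r})$. Then $\sum_{\mathbf x}\mu(\mathbf x)M(\mathbf x)\prec q^{-r/20}\Lambda^k$.
\end{lemma}
\begin{proof}
We may assume that $\mu$ is a probability measure, by rescaling and adding an empty tuple with $M=0$. Draw $K:=\lceil q^{r/10}\rceil$ independent tuples $\mathbf x^i$ from $\mu$. Our sum is the mean of $K^{-1}\sum_iM(\mathbf x^i)$ over this sampling. Except with sampling probability $O(K^2q^{-3r})$, different tuples are at distance more than $r$, and then all their entries together form an $r$-free set $I$.

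Fix such a sample. By Lemma~\ref{lem:gauge}, $M(\mathbf x^i)=\pm M'(\mathbf x^i)+O_\prec(q^{-r/4}\Lambda^k)$. The signs are products of the $\xi_x$; as the tuples are odd, they are independent and uniform given $\sigma'$. Hoeffding's inequality gives $K^{-1}\sum_iM(\mathbf x^i)\prec K^{-1/2}\Lambda^k$. By Fubini's theorem and Markov's inequality, with very high probability in $\sigma$, this bound fails only on a set of samples of probability at most $1/N$. On all exceptional samples we use $M\prec\Lambda^k$.
\end{proof}

\begin{lemma}[Equidistribution]\label{lem:equi}
For $\ell\ge2L_0$ we have
\begin{equation}\label{eq0}
\avg{F_{\ell+2}}=\zeta^2\avg{F_\ell}+O_\prec(N^{-c}\Lambda).
\end{equation}
For $\ell\ge2L_0+2J$, $\rho\ge\rho_0$ and all edges $e,f$ we have
\begin{align}
\textstyle\sum_x(P^\rho)_{ex}F_\ell(x,x)&=\avg{F_\ell}+O_\prec(N^{-c}\Lambda),\label{eq1}\\
\textstyle\sum_{x,y}(P^\rho)_{ex}(P^\rho)_{fy}|F_\ell(x,y)|^2&\prec N^{-2}\hs{F_{\ell-2J}}^2+N^{-c}\Lambda^2,\label{eq2}\\
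N^{-1}\textstyle\sum_xF_\ell(x,x)F_\ell(\bar x,\bar x)&=\avg{F_\ell}^2+O_\prec(N^{-c}\Lambda^2),\label{eq3}\\
N^{-1}\textstyle\sum_xF_\ell(x,\bar x)\wt F_\ell(x,\bar x)&=(\zeta\wt\zeta)^{2J}N^{-2}\Tr F_{\ell-2J}\wt F_{\ell-2J}+O_\prec(N^{-c}\Lambda^2).\label{eq4}
\end{align}
\end{lemma}
\begin{proof}
Let $x_j,y_j$ be two non-backtracking random walks with independent steps, and let $\mathsf E$ be the expectation over them. We consider two situations:
\begin{enumerate}[(a)]
\item $(x_0,y_0)=(e,f)$ and $j\ge4r$;
\item $x_0$ is uniform, $y_0=\bar x_0$ and $j\ge0$.
\end{enumerate}
In both, the laws of $x_j$ and $y_j$ have atoms $O(q^{-4r})$ by \eqref{atoms}. Call a pair of edges \emph{good} if their $2q$ children are distinct and form an $r$-free set. We claim that $(x_j,y_j)$ is good with probability $1-O(N^{-c})$.

In situation (a) it suffices that the balls of radius $r+3$ around $x_j$ and $y_j$ are disjoint trees. They meet with probability $O(q^{2r-4r})$. Given $x_{j-4r}$, there is by \ref{ass:B} only one cycle that can lie in the first ball, and it does so with probability $O(Rq^{r-4r})$. The same applies to the second ball. This also covers situation (b) for $j\ge4r$, by conditioning on $x_0$. For $j<4r$ it suffices that the ball of radius $5r+5$ around $x_0$ is a tree, since the two walks then move away from each other in this tree. The uniform law is stationary, so the previous argument with $\lfloor R/2\rfloor$ in place of $4r$ bounds the probability of failure by $O(Rq^{5r-R/2})$.

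Let $M_\ell(x,y)$ be $F_\ell(x,y)\wt F_\ell(x,y)$ or $F_\ell(x,x)\wt F_\ell(y,y)$. We apply \eqref{rec} to all four indices of $M_{\ell+2}(x,y)$. The signs $\sigma_x,\sigma_y$ each occur twice and cancel. We obtain $(\zeta\wt\zeta)^2q^{-2}$ times a sum over two children $x',x''$ of $x$ and two children $y',y''$ of $y$. The terms with $x'=x''$ and $y'=y''$ represent one step of the two walks. If $(x,y)$ is good, all other terms are indexed by odd tuples. Lemma~\ref{lem:odd} therefore gives
\[
\mathsf E\,M_{\ell+2}(x_j,y_j)=(\zeta\wt\zeta)^2\,\mathsf E\,M_\ell(x_{j+1},y_{j+1})+O_\prec(N^{-c}\Lambda^2)\qquad\text{for }\ell\ge2L_0 .
\]
In the same way $\mathsf E\,F_{\ell+2}(x_j,x_j)=\zeta^2\mathsf E\,F_\ell(x_{j+1},x_{j+1})+O_\prec(N^{-c}\Lambda)$. In situation (b) this is \eqref{eq0}.

We iterate these relations $J$ times. By \eqref{mix} the two positions are then independent and uniform, up to a negligible error. Moreover $\zeta^{2J}\avg{F_{\ell-2J}}=\avg{F_\ell}+O_\prec(N^{-c}\Lambda)$ by \eqref{eq0}. Situation (a), started at $j=\rho$, gives \eqref{eq1} and, with $\wt F$ the complex conjugate family, \eqref{eq2}. Situation (b) gives \eqref{eq3} and \eqref{eq4}.
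\end{proof}

\subsection{Bound on the entries}
\begin{lemma}\label{lem:entry}
For $\ell\ge L$ we have
\[
\mx{F_\ell}\prec\max_{L_0\le k\le\ell}\big(|\avg{F_k}|+N^{-1}\hs{F_k}\big)+N^{-c}\Lambda .
\]
\end{lemma}
\begin{proof}
Fix edges $e,f$, and let $\cN_\rho$ be the subgraph induced on the vertices within distance $\rho$ of their endpoints. For $\rho\le r_*$ it has at most two components, each with at most one cycle. As $\rho$ grows, the pair (number of components, number of cycles) changes at most three times. Hence for some $\rho\in\{100^i\rho_0:0\le i\le3\}$ the graph $\cN_{100\rho}$ is obtained from $\cN_\rho$ by attaching trees. Let $I_0$ be the set of edges leaving $\cN_\rho$, and let $I$ be the set of edges reached from $I_0$ in $\rho$ steps. Then $I$ is $50\rho$-free and $|I|\lesssim q^{2\rho}$.

We expand both indices of $F_\ell(e,f)$ by \eqref{rec}, stopping each path when it reaches $I_0$ or after $R$ steps. At most $O(q^\rho)$ paths stay in $\cN_\rho$ for $R$ steps, each with weight at most $q^{-R/2}$. So, up to an error $O_\prec(q^{2\rho-R/2}\Lambda)$, the entry $F_\ell(e,f)$ is a sum of $R^2$ terms, one for each pair of stopping times, of the form
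\[
\sum_{x_0,y_0\in I_0}\alpha(x_0)\wt\alpha(y_0)F_{k+2\rho}(x_0,y_0),\qquad k\ge2L_0+2J .
\]
Here $\|\alpha\|_2^2,\|\wt\alpha\|_2^2\le2$, since at most two paths of a given length end in a given edge. After $\rho$ further steps such a term becomes $\sum_{x,y\in I}a_x\wt a_yF_k(x,y)$. If $x_0\in I_0$ is the ancestor of $x$, then $(a_x,\wt a_x)=\pm\zeta^\rho q^{-\rho/2}(\alpha(x_0),\wt\alpha(x_0))$. These coefficients do not depend on the signs of the edges in $I$.

The terms with $x=y$ add up to $\zeta^{2\rho}\sum_{x_0}\alpha(x_0)\wt\alpha(x_0)\sum_x(P^\rho)_{x_0x}F_k(x,x)$, which is bounded by \eqref{eq1}. For the others we use Lemma~\ref{lem:gauge} with $r=50\rho$, then the Hanson-Wright inequality in $\xi$ given $\sigma'$, and then Lemma~\ref{lem:gauge} again:
\begin{align*}
\sum_{x\ne y}a_x\wt a_yF_k(x,y)&=\sum_{x\ne y}a_x\wt a_y\xi_x\xi_yF'_k(x,y)+O_\prec(q^{-10\rho}\Lambda)\\
&\prec\Big(\sum_{x,y}|a_x|^2|\wt a_y|^2|F_k(x,y)|^2\Big)^{1/2}+q^{-10\rho}\Lambda .
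\end{align*}
The last sum is bounded by \eqref{eq2}, applied to each pair $x_0,y_0\in I_0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:long}}
We first take $F_\ell=\wt F_\ell=Y_\ell$ and $\delta=\gamma/80$. By Lemma~\ref{lem:short}, the hypothesis \eqref{hyp} holds with $\nu_0=N^{-\gamma/40}$ and $L_0=R$, so that $\Lambda\le N^{-\delta}$ with very high probability. Moreover $|\avg{Y_k}|+N^{-1}\hs{Y_k}\prec\nu$ by \eqref{short}. Thus Lemma~\ref{lem:entry} shows that \eqref{hyp} also holds with $(\nu+N^{-c}\nu_0,L)$ in place of $(\nu_0,L_0)$. After a bounded number of iterations we obtain \eqref{hyp} with $\nu_0=\nu$ and some $L_0\lesssim\log N$.

We fix this $L_0$ and the corresponding $L$, and now take $\zeta=z$, so that $F_L=E$. In view of \eqref{levels}, the claims \eqref{long1}--\eqref{long4} are \eqref{eq0}, Lemma~\ref{lem:entry}, \eqref{eq3} and \eqref{eq4}, respectively. \qed

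\section{Proof of universality}\label{sec:univ}

Set $\kappa:=(\cA n)^{-1/3}$ and $x_i:=\kappa^{-2}(\lambda_i-2)$. For $w\in\C\setminus\R$ and $\lambda=2+\kappa^2w$ we define
\[
s(w):=\frac{m_d(2)-\avg{G(\lambda)}}{\cA\kappa}=\frac{m_d(2)}{\cA\kappa}+\sum_i\frac1{x_i-w},\qquad s[w,\wt w]:=\frac{s(w)-s(\wt w)}{w-\wt w}.
\]
Let $s_-$ be the same function for $-H$. We use the case $\beta=1$ of the edge convergence criterion of Bourgade and Huang, in the following form.

\begin{theorem}[{\cite[Section 1.1]{BH}}]\label{thm:BH}
For each $n$ let $s(w)$ be a real constant plus $\sum_{i=1}^n(x_i-w)^{-1}$, with random real $x_i$, and put
\[
\mathcal L(w_1,\dots,w_p):=\big(\partial s(w_1)+s(w_1)^2-w_1\big)\prod_{j=2}^ps(w_j)+2\sum_{j=2}^p\partial_{w_j}s[w_1,w_j]\prod_{i\ne1,j}s(w_i).
\]
If $\Ex\mathcal L\to0$ uniformly on compact subsets of $(\C\setminus\R)^p$ for every $p\ge1$, then $\sum_i\delta_{x_i}$ converges in distribution, for the vague topology, to the Airy$_1$ process.
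\end{theorem}

\subsection{Loop equations}
We prove slightly more than is needed for Theorem~\ref{thm:BH}. A larger range of parameters will control the top eigenvalue, and an extra factor will give the independence of the edges.

\begin{proposition}\label{prop:loop}
Fix $p\ge1$ and a compact set $K\subset\C\setminus\R$. Let $\varphi$ be a smooth function, bounded together with its derivatives, of the values of $s_-$ at finitely many fixed points. There are $c,C>0$ such that for all small $\epsilon>0$,
\[
\Ex[\varphi\,\mathcal L(w_1,\dots,w_p)]=O(N^{-c+C\epsilon})\qquad\text{uniformly for }w_j\in K+[0,N^\epsilon].
\]
\end{proposition}
\begin{proof}
We enlarge $K$ as needed, so that Cauchy's estimates apply to $w$-derivatives. For $w$ in the upper half plane, $\lambda$ is within $O(N^{-2/3})$ of a point $\lambda_0\in\DD$ with $\Im\lambda_0=N^{-2/3}\sim\Im\lambda$. By the spectral theorem, $\mx{G(\lambda)-G(\lambda_0)}\lesssim\max_v|\Im G_{vv}(\lambda_0)|\prec N^{-1/3}$. Hence \eqref{Lambda}, \eqref{EG} and \eqref{Zb} give
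\begin{equation}\label{micro}
\Lambda(z)\prec N^{-1/3},\quad \hs G\prec N^{2/3},\quad s(w)\prec N^\epsilon,\quad \|Z_b\|+\|\partial_wZ_b\|\prec t_b:=p_b+N^{-1/3}.
\end{equation}
The lower half plane follows by conjugation. The bounds on $\Lambda,G,Z_b$ also hold at $-z$, which corresponds to reversing all signs.

Put $h:=\cA\kappa^2/d\sim N^{-2/3}$, and write $U\approx V$ if $U-V\prec hN^{-c+C\epsilon}$. We have $1-z=\kappa\sqrt w+O(\kappa^2|w|)$, and $\partial_zm_d=\cA$ at $z=1$. Thus $\Delta=\cA\kappa(\sqrt w-s)+O(\kappa^2|w|)$, and
\begin{equation}\label{Pmicro}
\cP\approx h\big(2\sqrt w(\sqrt w-s)-(\sqrt w-s)^2\big)=h(w-s^2).
\end{equation}

Next, $E$ differs from the term containing $G$ in \eqref{wood} by a matrix of Hilbert-Schmidt norm $O_\prec(N^{1/2})$. Denoting the matrix \eqref{SS} by $V$, we get
\[
N^{-2}\Tr E\wt E=\frac{\Tr GV\wt GV}{N^2q(1-u^2)(1-\wt u^2)}+O_\prec(N^{-5/6}).
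\]
If $\wt z$ belongs to a parameter $\wt w$ at the right edge, then $V=(q-1)^2/q+(z+\wt z)(\lambda-H)+O(N^{-1/3+\epsilon})$. The terms containing $\lambda-H$ contribute $O_\prec(N^{-5/6})$. Therefore
\begin{equation}\label{same}
(z\wt z)^{2J}N^{-2}\Tr E\wt E\approx\beta^2n^{-2}\Tr G\wt G=h\,s[w,\wt w].
\end{equation}
If instead $\wt z$ is at the left edge, then every eigenvalue is at distance $\gtrsim1$ from one of the two spectral parameters. Hence $|\Tr GV\wt GV|\lesssim\sqrt n(\hs G+\hs{\wt G})$, and
\begin{equation}\label{opposite}
N^{-2}\Tr E\wt E\approx0 .
\end{equation}

We apply \eqref{sbp} at $w_1$ with $\Phi=\varphi\prod_{j\ge2}s(w_j)$. By \eqref{quad1}, \eqref{Pmicro} and \eqref{same}, its left side is
\[
\approx-h\Ex\big[\big(\partial s(w_1)+s(w_1)^2-w_1\big)\Phi\big].
\]
For the right side, \eqref{flip1} gives $(1+2Z_b)^{-1}=1+2Z_b^b$ and
\[
s(w)-s^b(w)=\partial_w\log\det(1+2Z_b)=2\partial_w\Tr Z_b+O_\prec(t_b^2).
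\]
The same holds for $s_-$, with $Z_b$ evaluated at $-z$. We expand $\Phi-\Phi^b$ to first order. The remainder is negligible because $N^{-1}\sum_bt_b^3\prec\nu^2$. The first order terms are evaluated by \eqref{quad2}, differentiated in the second parameter. By \eqref{opposite}, those in which $\varphi$ is differentiated are negligible. By \eqref{same}, the others give
\[
\approx2h\sum_{j\ge2}\Ex\Big[\varphi\,\partial_{w_j}s[w_1,w_j]\prod_{i\ne1,j}s(w_i)\Big].
\]
Dividing by $h$ proves the claim.
\end{proof}

\subsection{Tightness and independence}
\begin{lemma}\label{lem:tight}
We have $\Ex|s(\ii)|\lesssim1$, and $\Prob(x_1\ge y)\lesssim y^{-1}+N^{-1}$ for $y\ge5$.
\end{lemma}
\begin{proof}
Fix a small $\epsilon>0$. Let $w=x+\ii$ with $0\le x\le N^\epsilon$, and put $Q:=s(w)^2-w$. Since $Q\bar Q^2$ is a polynomial in $s(w)$ and $s(\bar w)$, we may use it in place of the product $\prod_{j\ge2}s(w_j)$ in Proposition~\ref{prop:loop}, by linearity. Both $|\partial s(w)|$ and $|\partial_{\wt w}s[w,\wt w]|$ at $\wt w\in\{w,\bar w\}$ are at most $\sum_i|x_i-w|^{-2}=\Im s$. Hence
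\[
\Ex|Q|^4\lesssim1+\Ex\big[|Q|^3\Im s+|Q|^2|s|\Im s\big].
\]
From $Q=(s-\sqrt w)(s+\sqrt w)$ we get $(\Im s)^2\lesssim1+|Q|$. Then also $|s|\Im s\le|\Im(s^2)|+(\Im s)^2\lesssim1+|Q|$. It follows that $\Ex|Q|^4\lesssim1$, uniformly in $x$. For $x=0$ this gives the first claim.

If $x\ge4$ and some $x_i$ lies within distance $1$ of $x$, then $\Im s\ge1/2$ while $\Im\sqrt w\le1/4$. Both factors of $Q$ then have modulus at least $1/4$, and one of them at least $\sqrt x$. So this event has probability $O(x^{-2})$. We sum over the integers $x\in[y-1,N^\epsilon]$ and use Corollary~\ref{cor:out} for the remaining range.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Let $\mu_+,\mu_-$ be the point processes of the poles of $s$ and $s_-$. By Lemma~\ref{lem:tight} and Montel's theorem, $(s,s_-)$ is tight for locally uniform convergence on the upper half plane. The pair $(\mu_+,\mu_-)$ depends continuously on $(s,s_-)$ in the vague topology.

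Take $\varphi\ge1$ as in Proposition~\ref{prop:loop}. Theorem~\ref{thm:BH} applies to the probability measure with density $\varphi/\Ex\varphi$, and shows that $\mu_+$ converges to the Airy$_1$ process under this measure. As $\varphi$ is arbitrary, in every subsequential limit $\mu_+$ is an Airy$_1$ process independent of $s_-$, hence of $\mu_-$. By symmetry $\mu_-$ is an Airy$_1$ process as well. By Lemma~\ref{lem:tight} no point escapes to $+\infty$, so the $k$ largest points of the two processes converge jointly. Since $F_1$ is continuous, \eqref{69} follows.
\end{proof}

\section{Ramanujan towers}\label{sec:tower}

We need a form of Assumption \ref{ass:B} that improves under lifting. For a subgraph $\fh$ let $|\fh|$ be its number of bonds. The \emph{rank} of a connected graph is its number of independent cycles. A \emph{bicycle} is a connected subgraph of rank two without vertices of degree one. For a small constant $t=t(d)>0$ put
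\[
W(X):=\sum_{\text{bicycles }\fh\subset X}t^{|\fh|}.
\]
Let $\mathcal C$ be the class of $d$-regular Ramanujan graphs with $W(X)\le N^{-1/10}$ and $T(X)\le N^{1/4}$. A ball of radius $R$ with two cycles contains a bicycle with at most $4R+2$ bonds. Hence all graphs in $\mathcal C$ satisfy \ref{ass:A}--\ref{ass:C} with the same $\gamma=\gamma(d)$.

\begin{lemma}\label{lem:W}
If $t$ is small enough, then $\Ex W(X^\sigma)\le0.55\,W(X)$ for every simple $d$-regular graph $X$.
\end{lemma}
\begin{proof}
Let $\fh'$ be a bicycle of $X^\sigma$ and $\fh$ its image in $X$. The projection is locally injective, so $\fh$ has minimal degree at least two and rank at least two. We will use that a connected graph of rank three with minimal degree at least two consists of at most six \emph{branches}, i.e.\ maximal paths whose inner vertices have degree two. There are three cases.

Suppose first that $\fh'$ projects injectively. A bicycle of $X$ has two such lifts with probability $1/4$, and none otherwise. The expected contribution is $W(X)/2$.

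Suppose next that $\fh$ has rank two and the projection is not injective. Then $\fh'$ has more vertices than $\fh$, hence more bonds. It is a union of branches of the preimage of $\fh$, which is connected of rank three. The contribution is at most $2^6tW(X)$.

Finally, suppose that $\fh$ has rank at least three. Take a connected subgraph of rank three and minimal degree at least two, and delete its longest branch. What remains contains a bicycle $\fh_0$ with $|\fh_0|\le\frac56|\fh'|$. At most $d^{2k}$ connected subgraphs with $k$ bonds contain a given vertex. So all $\fh'$ belonging to a given $\fh_0$ contribute at most $2\sum_{k\ge6|\fh_0|/5}(d^2t)^k$. For small $t$ this is at most $0.01\,t^{|\fh_0|}$.
\end{proof}

\begin{lemma}\label{lem:T}
For $X\in\mathcal C$, the probability that $\|H\|\le2$ and $T(X^\sigma)>(2N)^{1/4}$ is $o(1)$.
\end{lemma}
\begin{proof}
A closed path has two closed lifts if its sign is positive, and none otherwise. So in passing to $X^\sigma$ the trace $\Tr P^\ell$ changes by $U_\ell:=q^{-\ell/2}\Tr B^\ell$. Since $2^{1/4}>1.18$, it suffices to show that $U_\ell\le0.18N^{1/4}$ for all $\ell$.

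For $\ell\le R$, each closed path winds around a single cycle, and the cycles of length at most $R$ are disjoint. Their signs are therefore independent. Hence $\operatorname{Var}U_\ell\le2\ell q^{-\ell}T(X)$. The mean vanishes unless $\ell\ge6$ is even, and then $\Ex U_\ell=q^{-\ell/2}\Tr P^{\ell/2}\le T(X)/8$. By Chebyshev's inequality the desired bound holds for all $\ell\le R$ with probability $1-O(N^{-1/4})$.

For $R<\ell\le2\log_qN$ we have $U_\ell\prec q^{-R/2}N^{1/4}$ by \eqref{short}. If $\|H\|\le2$, then $B$ has spectral radius at most one by \eqref{ihara}, so $|U_\ell|\le1$ for all larger $\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
(i) Assumption \ref{ass:A} holds with probability $1-o(1)$ by Friedman's theorem \cite{Fr}. In the configuration model, $k$ given pairs of half-edges are matched with probability at most $\prod_{i=1}^k(N-2i+1)^{-1}\le(C/N)^k$, and conditioning on simplicity costs a constant factor. A bicycle with $k$ bonds has $k-1$ vertices and one of $O(k^2)$ shapes. Hence $W(X)$ has mean $O(1/N)$ for small $t$, which gives \ref{ass:B}.

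Similarly, the mean number of cycles of length $\ell\le J$ is $O(q^\ell)$. Every closed path contains a cycle, so Lemma~\ref{lem:count} gives $\Tr P^\ell\le(\log N)^C\sum_{|\mathfrak c|\le J}q^{-|\mathfrak c|}$ for $\ell\le J$, where the sum runs over cycles $\mathfrak c$. For $\ell>J$ we use \eqref{mix}. By Markov's inequality,
\begin{equation}\label{typical}
W(X)\le N^{-1/10}\quad\text{and}\quad T(X)\le N^{1/4}\qquad\text{with probability }1-o(1).
\end{equation}

(ii) Here $p\equiv1\bmod4$ is a large prime modulo which $q$ is a square. By \cite{LPS}, $X^{q,p}$ is a Ramanujan Cayley graph with $n\sim p^3$ vertices. Its paths with $\ell\ge1$ edges from a given vertex to itself inject into the integer solutions of
\[
x_0^2+4p^2k=q^\ell,\qquad k=x_1^2+x_2^2+x_3^2\ge1 .
\]
For given $k,\ell$, the field $\mathbb Q(\sqrt{-k})$ has at most $6(\ell+1)$ integers of norm $q^\ell$. Hence only $O(y^{1/2}\log^2y)$ primes $p\le y$ admit a solution with $q^\ell<p^{5/2}$. For the other primes the girth is at least $\frac52\log_qp$, which gives \ref{ass:B}.

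The number $x_0$ lies in one of two residue classes modulo $p^2$, and $k$ has $O(k^{1/2+\epsilon})$ representations as a sum of three squares. So for $\frac52\log_qp\le\ell\le J$,
\[
\Tr P^\ell\lesssim N^\epsilon p^3q^{-\ell}\Big(1+\frac{q^{\ell/2}}{p^2}\Big)\frac{q^{\ell/2}}p\lesssim N^{1/4+\epsilon}.
\]
Together with \eqref{mix} this gives \ref{ass:C}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Let $X\in\mathcal C$ be large. By \eqref{69}, the lift $X^\sigma$ is Ramanujan with probability at least $0.68$. By Lemma~\ref{lem:W} and Markov's inequality, $W(X^\sigma)>(2N)^{-1/10}$ has probability at most $0.55\cdot2^{1/10}<0.6$. With Lemma~\ref{lem:T} we conclude that $\Prob(X^\sigma\in\mathcal C)\ge0.08-o(1)$. By induction, every sufficiently large graph in $\mathcal C$ is the base of an infinite tower in $\mathcal C$.

By \cite{HMY}, a uniformly random $d$-regular graph is Ramanujan with probability bounded away from zero as $n\to\infty$. So \eqref{typical} shows that almost all Ramanujan graphs belong to $\mathcal C$.
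\end{proof}

\appendix
\section{Auxiliary results}

Only Assumption \ref{ass:B} is used here. We write $\mathrm{plog}$ for any quantity bounded by a fixed power of $\log N$. We start from the following observation.

\smallskip
\noindent$(*)$ \emph{Given a vertex $v$, a set $\mathcal V$ of $O(\log N)$ vertices and $j\le R$, there are only $\mathrm{plog}$ paths with $j$ edges starting at $v$ whose last vertex lies in $\mathcal V$ or occurs earlier on the path.}
\smallskip

\noindent Indeed, a repeated vertex lies on the unique cycle in the ball of radius $R$ around $v$, or on the geodesic from $v$ to this cycle. So there are $O(\log N)$ possible last vertices, and at most two paths for each.

\begin{lemma}\label{lem:count}
Fix $k$, and let $\ff$ be a subgraph with $O(\log N)$ vertices. Consider the $k$-tuples of paths with $O(\log N)$ edges such that every component of their union $\fh$ meets $\ff$. The sum of $q^{-|\fh\setminus\ff|}$ over these tuples is $\mathrm{plog}$, where $|\fh\setminus\ff|$ counts the bonds of $\fh$ that are not in $\ff$.
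\end{lemma}
\begin{proof}
Cut the paths into a bounded number of pieces with at most $R$ edges. This can be done so that, suitably ordered and oriented, each piece starts at a vertex of $\ff$ or of an earlier piece. There are $\mathrm{plog}$ choices for the cuts, the order, the orientations and the starting points.

For each piece consider the last time at which it visits a vertex seen before, in $\ff$, in an earlier piece or in the piece itself. By $(*)$ there are $\mathrm{plog}$ choices for the piece up to this time. Its remaining $j$ edges use $j$ new bonds and can be chosen in $O(q^j)$ ways, which is compensated by the weight.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:short}]
The bound for $\ell\le R$ follows from \eqref{atoms}. For the others we use Markov's inequality for high moments. Each moment below is a sum over $2p$-tuples of paths with $\ell$ steps. Only tuples in which every sign occurs an even number of times contribute. Each has weight $q^{-p\ell}\lesssim q^{-|\fh|}$, where $\fh$ is the union of the paths.

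In $\Ex\Tr Y_\ell^{2p}$ the graph $\fh$ is connected. Lemma~\ref{lem:count}, with $\ff$ a single vertex, bounds this moment by $N\cdot\mathrm{plog}$. Hence $\|Y_\ell\|\prec1$.

In the $p$-th moment of the sum in \eqref{short}, $\fh$ has at most $p$ components and each contains a cycle. Let $\ff$ consist of one cycle from each component. The sum of $q^{-|\mathfrak c|}$ over cycles $\mathfrak c$ of length $O(\log N)$ is $O(T(X)\log N)$. So the moment is at most $(1+T(X))^p\,\mathrm{plog}$. In the same way $\Ex(\Tr B^\ell)^{2p}\le(1+T(X))^{2p}\,\mathrm{plog}$.

It remains to bound $\Ex Y_\ell(e,f)^{2p}$ for $\ell\ge R$ and large $p$. All paths now start at one vertex $v$ and end at one vertex $v'$, and all other vertices of $\fh$ have degree at least two. Put $t:=\lfloor R/3\rfloor$ and measure distances within $\fh$. We distinguish two cases.

Suppose that all spheres around $v$ of radius at most $t$ have at most $p/2$ vertices. Then the first $t$ edges of the $2p$ paths lie in a ball with at most $1+pt/2$ bonds. Every other bond is used at least twice, so $|\fh|\le p(\ell+1)-pt/2+1$. By Lemma~\ref{lem:count} these tuples contribute at most $q^{-pt/2}\,\mathrm{plog}$.

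Suppose instead that the sphere of some radius $j\le t$ has more than $p/2$ vertices. The ball of radius $2t$ consists of a breadth-first tree and at most one further bond. For all but three vertices of the sphere, the subtree rooted there contains neither $v'$ nor an endpoint of this bond. We thus find $m:=\lfloor p/2\rfloor-3$ disjoint descending paths with $t$ edges, which we call \emph{rays}.

We construct a subgraph $\ff\subset\fh$, starting with $v'$ and the geodesics from $v$ to the rays. Take a ray not yet in $\ff$ and prolong it within $\fh$ until it first hits $\ff$, itself or another ray. In the last case, first add that other ray to $\ff$. Then add the prolonged ray. This can be repeated $\lfloor m/2\rfloor$ times. Each prolonged ray consists of some number $i\ge t$ of new bonds and ends at a vertex seen before. By $(*)$, applied to its last $t$ edges, it can be chosen in at most $q^{i-t}\,\mathrm{plog}$ ways. Hence the sum of $q^{-|\ff|}$ over all possible $\ff$ is at most $q^{-t\lfloor m/2\rfloor}\,\mathrm{plog}$. By Lemma~\ref{lem:count}, the contribution of this case obeys the same bound.

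Altogether $\Ex Y_\ell(e,f)^{2p}\le q^{-t(p/4-3)}\,\mathrm{plog}$, and therefore $Y_\ell(e,f)\prec q^{-t/8}\lesssim N^{-\gamma/40}$.
\end{proof}

\end{document}
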